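\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{invariant}[theorem]{Invariant}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\vis}{\mathrm{vis}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lap}{\mathbf{L}}
\newcommand{\SC}{\mathbf{S}}

\title{Dynamic Effective Resistances and Approximate Schur Complement\\ at High Precision on Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
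We study all-pairs effective resistances in planar and minor-free graphs under edge insertions and deletions. For $n$-vertex $K_h$-minor-free graphs with integer weights at most $W$, and any $\delta\in(0,1)$, we give a deterministic algorithm that maintains $(1\pm\eps)$-approximations in amortized update and query time $n^{\delta}(h\log(nW/\eps))^{O(1/\delta^3)}$. On planar graphs with polynomial weights this is $n^{o(1)}$ even when $\eps=2^{-n^{o(1)}}$. The previous bound, due to Goranci, Henzinger and Peng, was $\tilde O(\sqrt n/\eps^2)$, randomized. In the same time we maintain approximate Schur complements, electrical flows and the number of spanning trees.

The algorithm rests on a separator theorem for random walks. In a minor-free graph with arbitrary weights, polylogarithmically many absorbing vertices act as a balanced separator, up to an inverse polynomial error.

We also show that large clique minors are exactly the obstacle. Under the OMv conjecture, high-precision maintenance needs time $h^{1-o(1)}$ on weighted subgraphs of any explicit graph of polynomial size with a $K_h$ minor. In particular it needs time $n^{1/2-o(1)}$ on a grid with two layers.
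\end{abstract}

\section{Introduction}

The effective resistance between two vertices is the energy of the unit electrical flow between them. It underlies spectral sparsification~\cite{SS11} and fast algorithms for maximum flow~\cite{CKMST11}. In a static graph with $m$ edges, one resistance can be computed to relative error $\eps$ in $\tilde O(m\log(1/\eps))$ time~\cite{ST14}, so accuracy costs almost nothing.

In a dynamic graph, accuracy has been expensive. Goranci, Henzinger and Peng~\cite{GHP18} obtained update and query time $\tilde O(\sqrt n/\eps^2)$ for planar graphs, and for other graphs whose $O(\sqrt n)$-size separators can be found quickly. Sublinear bounds for general graphs followed~\cite{DGGP19,CGHPS20}, reaching $n^{2/3+o(1)}$ for constant $\eps$. All these algorithms sample edges or walks. They depend polynomially on $1/\eps$, and for $\eps\le 1/n$ they are no faster than recomputation. Some loss is unavoidable: it is shown in~\cite{GHP18} that, under the OMv conjecture, inverse polynomial accuracy on graphs with $O(\sqrt n)$-size separators needs $n^{1/2-o(1)}$ time per operation.

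The hard graphs in that lower bound are not planar. This leaves two questions about planar graphs. Is $\sqrt n$ a real barrier? Can the dependence on the accuracy be polylogarithmic, as it is in the static case? We show that the barrier can be removed and the dependence made polylogarithmic by a single algorithm, which works for every proper minor-closed class.

\paragraph{Effective Resistances.} Let $G=(V,E,w)$ be an undirected graph on $n$ vertices, with integer weights in $[1,W]$ and Laplacian $\Lap$. For $s,t$ in the same component, $R_G(s,t)=(\one_s-\one_t)^T\Lap^\dagger(\one_s-\one_t)$. Otherwise $R_G(s,t)=\infty$.

\paragraph{Minor-free graphs.} A $K_h$ minor consists of $h$ disjoint connected vertex sets, called branch sets, every two of which are joined by an edge. Planar graphs have no $K_5$ minor. Our algorithm is given $h$, and needs no embedding or decomposition of the graph. It supports three operations.
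\begin{itemize}
\item \textsc{Insert}$(u,v,w)$: add an edge of weight $w$. The graph must remain $K_h$-minor-free.
\item \textsc{Delete}$(u,v)$: remove an edge.
\item \textsc{EffectiveResistance}$(s,t)$: return $R_G(s,t)$ up to a factor $1\pm\eps$.
\end{itemize}
By \emph{amortized time $\tau$} we mean that preprocessing and any $q$ operations take $(n+q)\tau$ time in total. The cost of arithmetic on long numbers is included.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
Let $G$ be a dynamic graph that is $K_h$-minor-free at all times, and let $\eps,\delta\in(0,1)$. There is a deterministic fully dynamic algorithm that maintains $(1\pm\eps)$-approximations of all-pairs effective resistances with amortized update and query time
\[
\tau=n^{\delta}\cdot\bigl(h\log(nW/\eps)\bigr)^{O(1/\delta^3)} .
\]
\end{theorem}

The constant in the exponent is absolute, and $\delta$ may depend on $n$. Hence $\tau=n^{o(1)}$ whenever $h\log(W/\eps)=n^{o(1)}$. If $h$ and $\log(W/\eps)$ are polylogarithmic, then $\tau=\exp(O(\log^{3/4}n\,(\log\log n)^{1/4}))$. Since the algorithm is deterministic, it works against an adaptive adversary.

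Theorem~\ref{thm:main} follows from a dynamic vertex sparsifier. Approximate Schur complements are defined in Section~\ref{sec:schur}.

\begin{theorem}\label{thm:asc}
In the setting of Theorem~\ref{thm:main}, let $K$ be a set of at most $k$ terminals, subject to additions and removals. In amortized time $\tau$ one can deterministically maintain a set $T\supseteq K$ with $|T|\le 20k$, and a $(1\pm\eps)$-approximate Schur complement of $G$ onto $T$ with at most $k\tau$ edges.
\end{theorem}

High precision lets us subtract estimates and multiply many of them together. This gives dynamic algorithms for electrical flows with arbitrary demands and for counting spanning trees (Corollary~\ref{cor:apps}).

The structural result behind these algorithms is the following. A planar graph may need $\Omega(\sqrt n)$ vertices to block all paths between two large parts. To block almost all \emph{random walks}, far fewer suffice.

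\begin{theorem}\label{thm:sep}
Consider a random walk with a symmetric transition matrix on a $K_h$-minor-free graph with at most $n$ vertices. Suppose the walk is killed with probability at least $\mu$ in each step, and let $0<\zeta\le\mu\le1/n$. For every probability distribution $\nu$ on the vertices there is a set $X$ of $O(h^4\log^5(1/\zeta))$ vertices with the following property. For every starting vertex, the vertices that are visited more than $\zeta$ times in expectation before the walk hits $X$ have $\nu$-measure at most $1/2$.
\end{theorem}

Finally, the polynomial dependence on $h$ is necessary, regardless of the other features of the graph.

\begin{theorem}\label{thm:lower}
Let $F_1,F_2,\dots$ be graphs such that $F_h$, together with a $K_h$ minor in it, can be computed in $\poly(h)$ time. Let $\delta>0$. Unless the OMv conjecture is false, no fully dynamic algorithm maintains a $(1\pm h^{-2})$-approximation of the $s$--$t$ effective resistance in subgraphs of $F_h$ with $\poly(h)$ weights, using total time $\poly(h)+O(qh^{1-\delta})$ for $q$ operations.
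\end{theorem}

Thus, for weighted subgraphs of an explicit host graph, high precision is achievable in time $n^{o(1)}$ if the largest clique minor has order $n^{o(1)}$, and is not if the host has an explicit clique minor of order $n^{\Omega(1)}$. For example, the $h\times h$ grid admits time $n^{o(1)}$, while the $h\times h\times2$ grid requires $n^{1/2-o(1)}$.

\paragraph{Comparison to~\cite{GHP18}.} On minor-free graphs we replace $\sqrt n$ by $n^{\delta}$ and $\eps^{-2}$ by a power of $\log(1/\eps)$, and we remove randomization. Theorem~\ref{thm:main} also shows that the lower bound of~\cite{GHP18} cannot be extended to planar graphs. In other respects~\cite{GHP18} is stronger. Its bounds are worst-case, its algorithm covers separable graphs with large minors, and its lower bounds hold in the partially dynamic setting. We do not know whether Theorem~\ref{thm:main} holds with worst-case or with polylogarithmic time.

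\subsection{Our Techniques}

An entry of a Schur complement is a sum over walks. At high precision we cannot sample these walks, but we can discard entries that are extremely small. Our plan is to choose the terminals so that nearly all entries are extremely small.

To prove Theorem~\ref{thm:sep}, we repeatedly find one vertex that lies on a noticeable fraction of the walks between random endpoints. The net flow of these walks decomposes into paths. In a minor-free graph, two independent such paths meet with probability $\Omega(h^{-4})$. The main step shows that, in \emph{any} graph, this probability is at most a polylogarithmic factor times the largest fraction of walks through one vertex. We prove a local version of this inequality around each vertex, and add up the local versions using a partition of unity made of high powers of the Green's function.

We then measure a terminal set by the sum of the $p$-th powers of the entries of its Schur complement, for a very small $p$. This is a smoothed count of the non-negligible entries. If some vertex sees many terminals, Theorem~\ref{thm:sep} supplies a new terminal that lowers the count substantially. As a result, making a vertex a terminal changes only polylogarithmically many entries in the amortized sense.

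The algorithm stacks $O(1/\delta)$ such sparsifiers. They are not minor-free, so we cannot simply recurse. Instead we maintain that every vertex of the \emph{original} graph sees few terminals on each level. This lets us transfer walk separators from the original graph to every level, and then ordinary separators as well.

\paragraph{Other Related Work.} Hierarchies of vertex sparsifiers with periodic rebuilding were used for resistances in~\cite{CGHPS20}, and for $(1+\eps)$-approximate planar distances in $n^{o(1)}$ time in~\cite{FGPP24}. Karczmarz and W{\l}odarczyk~\cite{KW26} also recurse on a property weaker than planarity, for reachability. Dynamic Schur complements on separator trees are central to planar minimum cost flow~\cite{DGG22}. Recent work on dynamic resistances treats partially dynamic dense graphs~\cite{GKPZZ26} and expanders~\cite{PSYZ26}, with polynomial dependence on $1/\eps$.

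For discretized elliptic equations with bounded coefficients, it is well known that Green's functions can be compressed with polylogarithmic dependence on the accuracy~\cite{BH03,SSO21}. Theorem~\ref{thm:sep} is a counterpart with no geometry and no regularity of the weights. It is related in spirit to recurrence of planar graphs~\cite{BS01} and to localization of electrical flows~\cite{SRS18}.

Several ingredients are borrowed. The path crossing argument is from~\cite{BLR10,KL24}. Entrywise powers of Green's functions are known to obey the maximum principle~\cite{DMS09}. Our enlargement of terminal sets resembles projection closure in sparse graphs~\cite{DDF16}. Our divisions follow Frederickson~\cite{Fre87}, with separators found by repeated breadth-first search in the manner of~\cite{BKLLM25}. We prove the versions that we need.

\section{Preliminaries}\label{sec:prelim}

We assume $n\ge4$. Logarithms written $\log$ are binary, $\lambda=\lceil\log n\rceil$, and $T+x$ means $T\cup\{x\}$. The two statements in this section that need proof are proved in Appendix~\ref{app:prelim}.

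\subsection{A Property of Minor-Free Graphs}

\begin{lemma}[cf.~\cite{BLR10,KL24}]\label{lem:cross}
Let $\nu$ be a distribution on the vertices of a $K_h$-minor-free graph. For all $u,v$ in its support, let $\gamma_{uv}$ be a random, not necessarily simple, path from $u$ to $v$. Let $\gamma$ be obtained by drawing $u,v$ independently from $\nu$ and then drawing $\gamma_{uv}$. Then two independent copies of $\gamma$ share a vertex with probability at least $1/(2h^4)$.
\end{lemma}

\subsection{The OMv Conjecture}

The OMv conjecture states that no $O(N^{3-\delta})$-time algorithm, with $\delta>0$ and error probability $1/3$, multiplies an $N\times N$ Boolean matrix by $N$ vectors that arrive online. We use the following consequence.

\begin{theorem}[\cite{HKNS15}]\label{thm:oumv}
Assume the OMv conjecture and let $\delta>0$. No $O(N^{3-\delta})$-time algorithm with error probability $1/3$ can, given an $N\times N$ Boolean matrix $M$ and then $N$ pairs of Boolean vectors $(u,v)$, decide for each pair whether $u^TMv>0$ before seeing the next one.
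\end{theorem}

\subsection{Schur Complements and Walks}\label{sec:schur}

The \emph{Schur complement} of a positive semidefinite matrix $M$ onto a set $T$ of indices is the symmetric matrix $\SC$ with $x^T\SC x=\min\{y^TMy: y|_T=x\}$. For $M=\Lap$ it is the Laplacian of a graph on $T$ with the same effective resistances as $G$. A graph $H$ on $T$ is a \emph{$(1\pm\eps)$-approximate Schur complement} if $(1-\eps)\SC\preceq\Lap_H\preceq(1+\eps)\SC$.

Fix $0<\mu\le1/n$. A \emph{network} is a symmetric nonnegative matrix $A$, indexed by at most $n$ vertices, whose row sums are at most $1-\mu$. It is the transition matrix of a walk as in Theorem~\ref{thm:sep}. Its \emph{edges} are the pairs $x\ne y$ with $A(x,y)>0$, and it is $K_h$-minor-free if this graph is. The weight of a walk $x_0,\dots,x_j$ is $\prod_i A(x_{i-1},x_i)$. We use three sums of such weights.
\begin{itemize}
\item $g_X(u,v)$ is the weight of all walks from $u$ to $v$ that avoid $X$. It is $0$ if $u$ or $v$ is in $X$. The \emph{Green's function} is $g=g_\emptyset=(I-A)^{-1}$.
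\item For $x\notin T$ and $s\in T$, $P_T(x,s)$ is the weight of all walks from $x$ to $s$ that are in $T$ only at their last position.
\item An \emph{excursion} is a walk of length at least $1$ that is in $T$ exactly at its first and last positions. For $s,s'\in T$, $A[T](s,s')$ is the weight of all excursions from $s$ to $s'$.
\end{itemize}

\begin{fact}\label{fact:walk}
Let $A$ be a network.
\begin{enumerate}
\item $g(x,x)\ge1$, $\sum_y g(x,y)\le1/\mu$, and $\sum_sP_T(x,s)\le1$.
\item The walks from $u$ to $v$ that visit $t$ have weight $g(u,t)g(t,v)/g(t,t)$. The excursions from $s$ to $s'$ that visit $x\notin T$ have weight $P_T(x,s)P_T(x,s')/g_T(x,x)$. Moreover, $A[T+x](x,s)=P_T(x,s)/g_T(x,x)$.
\item $A[T]$ is a network, and $I-A[T]$ is the Schur complement of $I-A$ onto $T$. For $X\subseteq T$ and endpoints in $T$, the sums $g_X$, $P_X$ and $A[X]$ are the same in $A$ and in $A[T]$.
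\item If $0\le A'\le A\le A'+\eta$ entrywise, then passing from $A$ to $A'$ decreases each of the three sums by an amount in $[0,\eta/\mu^2]$.
\end{enumerate}
\end{fact}

We will often use the following consequences of items 1 and 2:
\begin{equation}\label{eq:triangle}
g(u,v)\ge\frac{g(u,t)g(t,v)}{g(t,t)},\qquad A[T](s,s')\ge\mu\,P_T(x,s)P_T(x,s').
\end{equation}

\section{Useful Properties of Minor-Free Networks}\label{sec:props}

In this section we prove Theorem~\ref{thm:sep}, use it to add terminals with few changes, and show which properties pass to Schur complements.

\subsection{Separators for Random Walks}

\begin{definition}
A network is \emph{$(\kappa,\zeta)$-walk-separable} if for every distribution $\nu$ on its vertices there is a set $X$ with $|X|\le\kappa$ such that $\nu\{v:g_X(u,v)>\zeta\}\le1/2$ for every vertex $u$.
\end{definition}

This property is preserved by decreasing entries and by taking principal submatrices. Theorem~\ref{thm:sep} says that $K_h$-minor-free networks have it with $\kappa=O(h^4\log^5(1/\zeta))$. We build $X$ one vertex at a time. Write
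\[
\vis_{uv}(t)=\frac{g(u,t)g(t,v)}{g(t,t)g(u,v)}
\]
for the fraction, by weight, of the walks from $u$ to $v$ that visit $t$.

\begin{lemma}\label{lem:heavy}
Let $A$ be a $K_h$-minor-free network and $\Lambda\ge\ln(1/\mu)$. Let $\nu$ be a distribution with $g(u,v)\ge e^{-\Lambda}$ for all $u,v$ in its support. Then some vertex $t$ satisfies $\vis(t):=\E_{u,v\sim\nu}\,\vis_{uv}(t)=\Omega(h^{-4}\Lambda^{-4})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Start with $X=\emptyset$ and consider the potential $\Psi=\E_{u,v\sim\nu}\ln(\zeta^3+g_X(u,v))$. Suppose that for some $o$ the set $S=\{v:g_X(o,v)>\zeta\}$ has $\nu(S)>1/2$. By~\eqref{eq:triangle}, $g_X(u,v)\ge\mu\zeta^2\ge\zeta^3$ for all $u,v\in S$. Apply Lemma~\ref{lem:heavy} to the network with $X$ deleted, with $\nu$ conditioned on $S$ and $\Lambda=3\ln(1/\zeta)$. Add the resulting vertex $t$ to $X$.

For $u,v\in S$ this multiplies $g_X(u,v)$ by $1-\vis_{uv}(t)$, so the corresponding logarithm in $\Psi$ drops by at least $\vis_{uv}(t)/2$. No term increases. Hence $\Psi$ drops by $\Omega(h^{-4}\Lambda^{-4})$. Since $\Psi$ stays in an interval of length $O(\Lambda)$, the process stops after $O(h^4\Lambda^5)$ steps.
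\end{proof}

The rest of this subsection proves Lemma~\ref{lem:heavy}. We restrict $A$ to the component that contains the support of $\nu$, so that $g>0$. For a function $F$ and an edge $e=xy$, write $|\nabla_eF|=|F(x)-F(y)|$. If $b$ is a positive vector with $Ab\le b$, then expanding the square gives
\begin{equation}\label{eq:ground}
\sum_{e=xy}A(e)\,b_xb_y\,|\nabla_e(F/b)|^2=\sum_xF(x)^2\frac{(Ab)_x}{b_x}-F^TAF\le F^T(I-A)F .
\end{equation}
Let $\phi_t=g(t,\cdot)/g(t,t)$. Then $\phi_t(t)=1$ and $\phi_t^T(I-A)\phi_t=1/g(t,t)$.

\paragraph{Random paths.} Fix $u,v$ in the support of $\nu$. Put $a=g(u,\cdot)$, $b=g(v,\cdot)$, $Z=g(u,v)$ and $\rho=a/b$. Define
\[
f(x,y)=\frac{A(x,y)(a_xb_y-a_yb_x)}{Z}=\frac{A(x,y)\,b_xb_y}{Z}\,(\rho_x-\rho_y).
\]
Since $Aa=a-\one_u$ and $Ab=b-\one_v$, the net flow of $f$ out of $x$ is $\one_u(x)-\one_v(x)$. The flow is acyclic because it goes in the direction of decreasing $\rho$. A path decomposition therefore gives a random path $\gamma_{uv}$ from $u$ to $v$ along which $\rho$ decreases, with $\Pr[e\in\gamma_{uv}]=|f(e)|$. Let $\gamma$ be the mixture of these paths as in Lemma~\ref{lem:cross}.

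For $e=xy$, let $a^*=\max(a_x,a_y)$ and $b^*=\max(b_x,b_y)$, and define
\[
c(e)=\frac{A(e)a^*b^*}{Z},\qquad d(e)=\min\bigl\{1,\max(|\nabla_e\ln a|,|\nabla_e\ln b|)\bigr\},\qquad m_{uv}(e)=c(e)d(e)^2 .
\]

\begin{claim}\label{cl:energy}
$|f(e)|\le2c(e)d(e)$ for every edge $e$, and $\sum_em_{uv}(e)\le54\Lambda$.
\end{claim}
\begin{proof}
The first part follows from $|a_xb_y-a_yb_x|\le a^*|\nabla_eb|+b^*|\nabla_ea|$, together with $|\nabla_eb|\le b^*d(e)$ and $|\nabla_ea|\le a^*d(e)$.

For the second part let $\psi_x=b_x(1-\ln(\mu b_x))$. Using $b=Ab+\one_v$, we get
\[
((I-A)\psi)_x=\sum_yA(x,y)\,b_y\ln\frac{b_y}{b_x}+\one_v(x)\,(1-\ln(\mu b_v)).
\]
Since $\mu b_v\le1$, the last term is at least $\one_v(x)=b_x-(Ab)_x\ge\sum_yA(x,y)(b_x-b_y)$. Also $b_y\ln(b_y/b_x)-b_y+b_x\ge(\sqrt{b_x}-\sqrt{b_y})^2$. Multiply by $a_x$, sum over $x$, and use $(I-A)a=\one_u$:
\[
\sum_{e=xy}A(e)(a_x+a_y)\bigl(\sqrt{b_x}-\sqrt{b_y}\bigr)^2\le\psi_u=Z(1-\ln(\mu Z))\le3\Lambda Z .
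\]
As $1-e^{-z/2}\ge\min(1,z)/3$ for $z\ge0$, we have $(\sqrt{b_x}-\sqrt{b_y})^2\ge b^*\min(1,|\nabla_e\ln b|)^2/9$. Thus $\sum_ec(e)\min(1,|\nabla_e\ln b|)^2\le27\Lambda$. Adding the same bound with $a$ and $b$ exchanged proves the claim.
\end{proof}

Define a measure on vertices by $m(z)=\E_{u,v}\bigl[\one_v(z)+\sum_{e\ni z}m_{uv}(e)\bigr]$. Its total mass is $O(\Lambda)$.

\paragraph{A local estimate.} Let $k=\lambda+1$. Partition the vertices into $O(\Lambda)$ classes $\{y:2^i\le g(y,y)<2^{i+1}\}$, and fix one class $U$. For $t\in U$ and $\alpha\in[1/2,1]$, let
\[
S_t(\alpha)=\{y\in U:\phi_t(y)\ge\alpha\},\qquad O_t(\alpha)=\{z:\phi_t(z)\ge\alpha(1-1/k)\}.
\]

\begin{claim}\label{cl:local}
$\Pr[\gamma\text{ meets }S_t(\alpha)]^2\le O(k^2)\,\vis(t)\,m(O_t(\alpha))$.
\end{claim}
\begin{proof}
Write $S=S_t(\alpha)$ and $O=O_t(\alpha)$. Fix $u,v$, and let $\pi_{uv}$ be the probability that $\gamma_{uv}$ meets $S$. For $y\in S$ we have $g(t,y)\ge g(t,t)/2\ge g(y,y)/4$. So~\eqref{eq:triangle} gives
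\begin{equation}\label{eq:compare}
a_t/2\le a_y\le4a_t,\qquad b_t/2\le b_y\le4b_t\qquad(y\in S).
\end{equation}
When $\gamma_{uv}$ meets $S$, let $y_0,y_1,\dots$ be its suffix starting at the first vertex in $S$. We bound $\pi_{uv}$ in two ways.

\emph{First bound: $\pi_{uv}\le2048\,\vis_{uv}(t)$.} We may assume $\vis_{uv}(t)\le1/16$. Let $\chi=b_t\phi_t/b$. By~\eqref{eq:compare}, $\chi\ge1/8$ on $S$. By~\eqref{eq:triangle}, $a_t\ge Zb_t/g(v,v)$, and so $\chi(v)=b_t^2/(g(t,t)g(v,v))\le\vis_{uv}(t)\le1/16$. Thus $\chi$ drops by at least $1/16$ along the suffix. Meanwhile $\rho$ decreases along the suffix, by at most $\rho(y_0)\le8a_t/b_t$ in total.

Let $f'(e)\le|f(e)|$ be the probability that the suffix exists and contains $e$. Summing over the edges with $f(e)\ne0$, Cauchy--Schwarz and~\eqref{eq:ground} give
\begin{align*}
\Bigl(\frac{\pi_{uv}}{16}\Bigr)^2\le\Bigl(\sum_ef'(e)|\nabla_e\chi|\Bigr)^2
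&\le\Bigl(\sum_ef'(e)|\nabla_e\rho|\Bigr)\Bigl(\sum_{e=xy}\frac{A(e)b_xb_y}{Z}|\nabla_e\chi|^2\Bigr)\\
&\le\frac{8\pi_{uv}a_t}{b_t}\cdot\frac{b_t^2}{Z\,g(t,t)}=8\pi_{uv}\vis_{uv}(t).
\end{align*}
This proves the first bound.

\emph{Second bound.} Let $E_O$ be the set of edges with an endpoint in $O$. Let $E'\subseteq E_O$ consist of those with $a^*\le11a_t$ and $b^*\le11b_t$. If the suffix never leaves $O$, then $v\in O$. Otherwise let $y_j$ be its first vertex outside $O$. The edges from $y_0$ to $y_j$ lie in $E_O$, and $\phi_t$ drops by at least $1/(2k)$ along them. If their $d$-values sum to less than $1$, then $\ln a$ and $\ln b$ change by less than $1$ along them, so by~\eqref{eq:compare} they all lie in $E'$. Therefore, whenever $\gamma_{uv}$ meets $S$,
\[
1\le\one[v\in O]+\sum_{e\in\gamma_{uv}\cap E_O}d(e)+2k\sum_{e\in\gamma_{uv}\cap E'}|\nabla_e\phi_t| .
\]
By Claim~\ref{cl:energy}, $|f(e)|d(e)\le2m_{uv}(e)$ and $|f(e)|\le2\sqrt{c(e)m_{uv}(e)}$. By~\eqref{eq:ground} for the all-ones vector, $\sum_{e\in E'}c(e)|\nabla_e\phi_t|^2\le121\,\vis_{uv}(t)$. Taking expectations and using Cauchy--Schwarz,
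\[
\pi_{uv}\le\one[v\in O]+2m_{uv}(E_O)+44k\sqrt{m_{uv}(E_O)\,\vis_{uv}(t)} .
\]

Now average both bounds over $u,v$. For $\pi=\E\,\pi_{uv}$ we obtain $\pi\le2048\,\vis(t)$ and $\pi\le2m(O)+44k\sqrt{m(O)\vis(t)}$. If $\pi\le4m(O)$, the claim follows from the first inequality. Otherwise it follows from the second.
\end{proof}

\paragraph{A partition of unity.} The sets $O_t(\alpha)$ may overlap heavily. The next claim gives weights under which the overlap is bounded.

\begin{claim}\label{cl:unity}
There are weights $\omega_t\in[0,1]$, $t\in U$, such that $F=\sum_{t\in U}\omega_t\phi_t^k$ satisfies $F\ge1$ on $U$ and $F\le1$ everywhere.
\end{claim}
\begin{proof}
Minimize $\frac12\sum_{t,y\in U}\beta_t\beta_yg(t,y)^k-\sum_t\beta_t$ over $\beta\in\mathbb R_{\ge0}^U$. A minimizer exists because $g\ge0$ and $g(t,t)\ge1$. By first-order optimality, $F=\sum_t\beta_tg(t,\cdot)^k$ is at least $1$ on $U$ and equals $1$ on the support of $\beta$.

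For $y$ outside this support and $t$ inside it, $g(t,y)=\sum_zA(y,z)g(t,z)$. Jensen's inequality then gives $F(y)\le\sum_zA(y,z)F(z)\le(1-\mu)\max F$. So the maximum of $F$ is attained on the support and equals $1$. Finally, set $\omega_t=\beta_tg(t,t)^k$, which is at most $F(t)\le1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:heavy}]
Let $\gamma'$ be an independent copy of $\gamma$. Let $\sigma(y)$ be the probability that $y$ is the first vertex of $\gamma$ that lies on $\gamma'$. By independence, $\sigma(S)\le\Pr[\gamma\text{ meets }S]^2$ for every set $S$. Put $\vis^*=\max_t\vis(t)$.

For $y\in U$, Claim~\ref{cl:unity} gives
\[
\sum_t\omega_t\int_{1/2}^1k\alpha^{k-1}\one[\phi_t(y)\ge\alpha]\,d\alpha\ge\sum_t\omega_t\bigl(\phi_t(y)^k-2^{-k}\bigr)\ge1-n2^{-k}\ge\tfrac12 .
\]
Multiply by $\sigma(y)$, sum over $y\in U$, and apply Claims~\ref{cl:local} and~\ref{cl:unity}:
\begin{align*}
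\sigma(U)&\le2\sum_t\omega_t\int_{1/2}^1k\alpha^{k-1}\sigma(S_t(\alpha))\,d\alpha
\le O(k^2)\vis^*\sum_t\omega_t\int_{1/2}^1k\alpha^{k-1}m(O_t(\alpha))\,d\alpha\\
&\le O(k^2)\vis^*\,(1-1/k)^{-k}\sum_zm(z)\sum_t\omega_t\phi_t(z)^k=O(k^2\Lambda)\vis^* .
\end{align*}
There are $O(\Lambda)$ classes, and $k=O(\Lambda)$. So $\gamma$ and $\gamma'$ meet with probability $O(\Lambda^4)\vis^*$. By Lemma~\ref{lem:cross} this probability is at least $1/(2h^4)$.
\end{proof}

\subsection{Adding Terminals with Few Changes}\label{sec:closure}

Let $\theta\le\mu$ be a power of two, and let $B$ be a $(\kappa,\theta^{3\lambda})$-walk-separable network with $\kappa\ge1$. Set
\[
p=1/\log(1/\theta),\qquad D=64\kappa/p .
\]
Thus $\theta^p=1/2\le\mu^p$. For a terminal set $T$, define
\[
\Phi(T)=\sum_{s\ne s'\in T}B[T](s,s')^p,\qquad\Delta(T)=\max_{x\notin T}\sum_{s\in T}P_T(x,s)^p .
\]
The first sum is over ordered pairs, and $\Delta(T)=0$ if every vertex is a terminal.

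\begin{lemma}\label{lem:step}
Write $\Delta=\Delta(T)$. Every $x\notin T$ satisfies $\Phi(T+x)\le\Phi(T)+2\Delta$. If $\Delta\ge D$, then some $t\notin T$ satisfies $\Phi(T+t)\le\Phi(T)-2\Delta^2/D$.
\end{lemma}
\begin{proof}
When $x$ is added, the old entries can only decrease, and the new entries satisfy $B[T+x](x,s)\le P_T(x,s)$. This proves the first part.

For the second part, let $x$ attain the maximum $\Delta$. Let $\nu(s)=P_T(x,s)^p/\Delta$, and let $X$ be the set that walk-separability gives for $\nu$. Call a pair $(s,s')$ of terminals \emph{good} if $s\ne s'$, neither lies in $X$, both $P_T(x,s)^p$ and $P_T(x,s')^p$ are at least $1/n$, and $g_X(s,s')\le\theta^{3\lambda}$. Since $\nu(s)\le1/\Delta$, the good pairs have $\nu\otimes\nu$-measure at least $1/2-(3+2\kappa)/\Delta\ge1/4$.

Let $(s,s')$ be good. Since $n^{-1/p}\ge\theta^\lambda$, inequality~\eqref{eq:triangle} gives $B[T](s,s')\ge\mu\theta^{2\lambda}\ge2\theta^{3\lambda}$. The excursions from $s$ to $s'$ that avoid $X\setminus T$ avoid all of $X$, so they weigh at most $\theta^{3\lambda}$. Hence at least half of the weight $B[T](s,s')$ visits $X\setminus T$. Let $\xi_{ss'}(t)$ be the fraction that visits $t$. By averaging, some $t\in X\setminus T$ satisfies
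\[
\sum_{(s,s')\text{ good}}\nu(s)\nu(s')\,\xi_{ss'}(t)\ge\frac1{8\kappa}.
\]
Adding $t$ multiplies $B[T](s,s')^p$ by $(1-\xi_{ss'}(t))^p\le1-p\,\xi_{ss'}(t)$. By~\eqref{eq:triangle}, $B[T](s,s')^p\ge\frac12\Delta^2\nu(s)\nu(s')$. So the old terms of $\Phi$ drop by at least $p\Delta^2/(16\kappa)=4\Delta^2/D$. The new terms add at most $2\Delta\le2\Delta^2/D$.
\end{proof}

This suggests Algorithm~\ref{alg:add}. In it, the matrices are computed exactly, and $\Delta$ and $\Phi$ are evaluated with additive error at most $1$. Each addition takes time polynomial in the bit size of $B$, in $\lambda$ and in $1/p$.

\begin{algorithm}[ht]
\caption{\textsc{AddTerminal}$(x)$}\label{alg:add}
\lIf{$x\notin T$}{add $x$ to $T$}
\While{the computed value of $\Delta(T)$ exceeds $D+1$}{
add to $T$ a vertex $t\notin T$ that minimizes the computed value of $\Phi(T+t)$\;}
\end{algorithm}

\begin{lemma}\label{lem:closure}
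Start with $T=\emptyset$. After $q$ calls of \textsc{AddTerminal} we have $\Delta(T)\le2D$, $|T|\le5q$ and $\Phi(T)\le4Dq$. Moreover, the sum of $\Delta(T)^2$ over all additions, measured just before each addition, is at most $8D^2q$.
\end{lemma}
\begin{proof}
Every call ends with $\Delta\le D+2\le2D$. So the first line of each call raises $\Phi$ by at most $4D$, and contributes at most $4D^2$ to the sum. An iteration of the loop has $\Delta>D$, and lowers $\Phi$ by at least $2\Delta^2/D-2\ge\Delta^2/D\ge D$. Since $\Phi\ge0$, there are at most $4q$ iterations, and they contribute at most $4D^2q$.
\end{proof}

\begin{corollary}\label{cor:sparse}
Every vertex set $S$ contains at most $64D|S|$ unordered pairs $s\ne s'$ with $B(s,s')\ge\theta^5$.
\end{corollary}
\begin{proof}
Call \textsc{AddTerminal} on every vertex of $S$. Since $B[T](s,s')\ge B(s,s')$, each such pair contributes at least $2/32$ to $\Phi(T)\le4D|S|$.
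\end{proof}

\subsection{Inheritance and Transitivity}

\begin{definition}
A set $T$ is \emph{$(d,\eta)$-closed} in a network if every $x\notin T$ has at most $d$ terminals $s\in T$ with $P_T(x,s)\ge\eta$. We call these terminals the \emph{hubs} of $x$.
\end{definition}

\begin{lemma}[Inheritance]\label{lem:inherit}
Let $A$ be $K_h$-minor-free, and let $T$ be $(d,\eta)$-closed in $A$, where $d\ge1$ and $\eta\le\mu^6$. Then $A[T]$ is $(O(d\,h^4\log^5(1/\eta)),\sqrt\eta)$-walk-separable.
\end{lemma}
\begin{proof}
Given $\nu$ on $T$, take $X$ from Theorem~\ref{thm:sep} with $\zeta=\eta$. Obtain $X'\subseteq T$ by replacing each vertex of $X\setminus T$ by its hubs.

Consider a walk between $u,v\in T$ that avoids $X'$ but not $X$. It visits some $x\in X\setminus T$, and then reaches $T$ at a vertex $s$ that is not a hub of $x$. Such walks weigh at most $\sum_{x,s}g(u,x)\,\eta\,g(s,v)\le\eta/\mu^2$. Thus $g_{X'}(u,v)\le g_X(u,v)+\eta/\mu^2$. Since $\eta+\eta/\mu^2\le\sqrt\eta$, the inequality $g_{X'}(u,v)>\sqrt\eta$ implies $g_X(u,v)>\eta$. Fact~\ref{fact:walk}(3) finishes the proof.
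\end{proof}

\begin{lemma}[Transitivity]\label{lem:trans}
Let $T'\subseteq T$ and $\eta\le1$. Suppose $T$ is $(d,\mu\eta)$-closed in $A$ and $T'$ is $(d',\mu^4\eta^3)$-closed in $A[T]$. Then $T'$ is $(d+d',\eta)$-closed in $A$.
\end{lemma}
\begin{proof}
The vertices of $T\setminus T'$ are covered by the second hypothesis. For $x\notin T$ and $s\in T'$,
\[
P_{T'}(x,s)=P_T(x,s)+\sum_{y\in T\setminus T'}P_T(x,y)P_{T'}(y,s).
\]
If this is at least $\eta$, then one of its terms is at least $\eta/n\ge\mu\eta$. The first term is that large for at most $d$ choices of $s$.

In the remaining case, some $y\in T\setminus T'$ has $P_T(x,y)\ge\mu\eta$ and $P_{T'}(y,s)\ge\mu\eta$. Fix one $y_0\in T\setminus T'$ with $P_T(x,y_0)\ge\mu\eta$, independently of $s$. By~\eqref{eq:triangle}, $A[T](y_0,y)\ge\mu^3\eta^2$. Hence $P_{T'}(y_0,s)\ge A[T](y_0,y)P_{T'}(y,s)\ge\mu^4\eta^3$, which holds for at most $d'$ choices of $s$.
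\end{proof}

Finally, the non-negligible entries of $A[T]$ form a graph that can be cut into small pieces. A \emph{division} of a graph is a family of nonempty vertex sets, called \emph{pieces}, such that every vertex and every edge lies in some piece. A \emph{boundary vertex} is one that lies in at least two pieces. The \emph{boundary size} is the number of pairs of a piece and a boundary vertex in it.

\begin{lemma}\label{lem:division}
Let $A$ be $K_h$-minor-free. Suppose $A[T]$ is $(\kappa,\theta^{3\lambda})$-walk-separable, with $\theta$, $\kappa$ and $D$ as in Section~\ref{sec:closure}. Let $H$ be a graph on $T$ such that $A[T](s,s')\ge\theta$ for each of its edges $ss'$. Given $H$, $h$, $D$ and $r\ge1$, one can deterministically compute a division of $H$ with pieces of size $\poly(r,h,D,\lambda)$ and boundary size at most $|T|/r$. The running time is $|T|\cdot\poly(r,h,D,\lambda)$.
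\end{lemma}

The proof is in Appendix~\ref{app:division}.

\section{Dynamic Algorithms for Effective Resistances in Minor-Free Graphs}

We first maintain Schur complements of networks up to a tiny additive error. We then translate the result to Laplacians.

\subsection{Dynamic Approximate Schur Complement}

\begin{theorem}\label{thm:network}
Let $\theta\le\mu^2$ be a power of two, and let $1\le k\le n$. Let $A$ be a $K_h$-minor-free network on $n$ vertices whose entries are multiples of $\theta$, and let $K$ be a set of at most $k$ vertices. An update changes $O(1)$ entries of $A$ or one element of $K$, preserving these conditions.

For every $\delta\in(0,1)$, one can deterministically maintain a set $T\supseteq K$ with $|T|\le20k$, and a network $\tilde A$ on $T$ with $\tilde A\le A[T]\le\tilde A+2\theta$. The amortized time is $\tau'=n^\delta(h\log(1/\theta))^{O(1/\delta^3)}$, and $\tilde A$ has at most $k\tau'$ edges.
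\end{theorem}

\paragraph{Data Structure.} Let $C$ be a sufficiently large absolute constant. We use levels $0,\dots,\ell$, with $\ell=\lceil C/\delta\rceil$, and the parameters
\[
r=\lceil(n/k)^{1/\ell}\rceil,\quad N_i=20k\,r^{\ell-i},\quad\theta_i=\theta^{(20\lambda)^{\ell-i}},\quad\eta_i=\theta_i^{6\lambda},\quad\Gamma=Ch^4\log^6(1/\eta_0).
\]
Level $i$ holds a set $T_i$ and a network $A_i$ on $T_i$. Level $0$ is $T_0=V$ and $A_0=A$, and the output is level $\ell$. Each update is processed level by level, in increasing order. Once level $i$ has been processed, it satisfies the following.

\begin{invariant}\label{inv}
\leavevmode
\begin{enumerate}
\item $K\subseteq T_i$ and $|T_i|\le N_i$.
\item The entries of $A_i$ are multiples of $\theta_i$, and $A_i\le A[T_i]\le A_i+2\theta_i$.
\item $T_i$ is $(\Gamma^i,\eta_i)$-closed in $A$.
\end{enumerate}
\end{invariant}

Level $0$ satisfies the invariant trivially. By Lemma~\ref{lem:inherit}, the invariant implies that $A[T_i]$ is $(\kappa_i,\theta_i^{3\lambda})$-walk-separable, where $\kappa_i=O(\Gamma^ih^4\log^5(1/\eta_0))$. The same then holds for every principal submatrix of $A_i$. Let $D_i=64\kappa_i\log(1/\theta_i)$. By the choice of $C$, we have $D_i\le\Gamma^{i+1}/8$.

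We now describe how level $i+1$ is maintained from level $i$. It is rebuilt from time to time. An \emph{epoch} of a level lasts from one rebuild until just before the next.

\paragraph{Initialization.} To rebuild level $i+1$, apply Lemma~\ref{lem:division} to the edges of $A_i$, with parameter $20r$. This gives pieces $V_j$ with boundary size at most $N_{i+1}/20$. There are at most $2n$ pieces.

For each piece, store the principal submatrix $B_j$ of $A_i$ on $V_j$. This copy is \emph{not changed} during the epoch, so it remains walk-separable. Run Algorithm~\ref{alg:add} on $B_j$ with parameters $\theta_i$ and $D_i$, and denote its terminal set by $T^j$. Call \textsc{AddTerminal} on every boundary vertex of $V_j$ and on every vertex of $K\cap V_j$.

During the epoch, $T_{i+1}$ is the union of the sets $T^j$ and of the vertices that have joined $T_i$ since the rebuild. Let $Q_j(s,s')$ be the weight of the excursions of length at least $2$ from $s$ to $s'$ in $B_j$, with respect to $T^j$. We store a lazy copy $\tilde Q_j$ of $Q_j$, described next. We also store the sums of these copies in search trees, and define
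\begin{equation}\label{eq:output}
A_{i+1}(s,s')=A_i(s,s')+\sum_j\tilde Q_j(s,s')\quad\text{rounded down to a multiple of }\theta_{i+1}
\end{equation}
for $s,s'\in T_{i+1}$.

\paragraph{Handling Terminal Additions.} Suppose Algorithm~\ref{alg:add} is about to add $t$ to $T^j$. Let
\[
J=\{t\}\cup\{s\in T^j:P_{T^j}(t,s)\ge\theta_i/n\},
\]
where $P$ is computed in $B_j$. Since $(\theta_i/n)^p\ge1/4$, we have $|J|\le1+4\Delta(T^j)$. After adding $t$, we refresh only the entries in $J\times J$. We set $\tilde Q_j(s,s')$ to $Q_j(s,s')-\theta_i$ rounded down to a multiple of $\theta_i$, or to $0$ if this is negative. The other new entries of $\tilde Q_j$ are $0$.

By Fact~\ref{fact:walk}(2), the other new entries of $Q_j$ are smaller than $\theta_i/n$. Also, every old entry outside $J\times J$ decreases by less than $\theta_i/n$. A piece has at most $n$ additions, so at all times
\begin{equation}\label{eq:lazy}
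0\le\tilde Q_j\le Q_j\le\tilde Q_j+2\theta_i .
\end{equation}
Every $s\in T^j$ with $B_j(t,s)>0$ lies in $J$, because then $P_{T^j}(t,s)\ge B_j(t,s)\ge\theta_i$. So the addition requires recomputing~\eqref{eq:output} only on $J\times J$.

\paragraph{Handling Updates.} After processing an update, level $i$ sends \emph{requests} to level $i+1$. There is one request for each new vertex of $T_i$, for each new vertex of $K$, and for each endpoint of a changed entry of $A_i$. Level $0$ sends $O(1)$ requests per update, and is never rebuilt. Algorithm~\ref{alg:update} shows how the requests are served.

\begin{algorithm}[ht]
\caption{\textsc{Update}}\label{alg:update}
apply the update to $A_0$ or $K$\;
\For{$i=0,\dots,\ell-1$}{
\eIf{level $i$ has just been rebuilt, or the requests sent to level $i+1$ in its current epoch number more than $N_{i+1}/10$}{
rebuild level $i+1$\;}{
\ForEach{requested vertex $x\notin T_{i+1}$}{
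\leIf{$x$ is new in $T_i$}{add $x$ to $T_{i+1}$}{call \textsc{AddTerminal}$(x)$ in the unique piece containing $x$}}
recompute~\eqref{eq:output} at the changed entries of $A_i$\;}}
\end{algorithm}

\begin{lemma}\label{lem:correct}
If level $i$ satisfies Invariant~\ref{inv} whenever level $i+1$ is processed, then level $i+1$ satisfies it afterwards.
\end{lemma}
\begin{proof}
In one epoch, the calls of \textsc{AddTerminal} and the direct additions number at most $N_{i+1}/20+k+N_{i+1}/10\le N_{i+1}/5$. So item 1 follows from Lemma~\ref{lem:closure}.

Let $x\in T_i\setminus T_{i+1}$. Then $x$ is not a boundary vertex, and its row in $A_i$ has not changed since the rebuild, because otherwise $x$ would have been requested. So $x$ lies in a unique piece $V_j$, which contains all its neighbors, and its row in $A_i$ agrees with its row in $B_j$. A walk from $x$ therefore stays in $V_j$ until it reaches $T_{i+1}$. It follows that $P_{T_{i+1}}(x,\cdot)$ in $A_i$ equals $P_{T^j}(x,\cdot)$ in $B_j$, and that
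\[
A_i[T_{i+1}](s,s')=A_i(s,s')+\sum_jQ_j(s,s').
\]
Together with~\eqref{eq:lazy} and Fact~\ref{fact:walk}(3,4), this gives $A_{i+1}\le A[T_{i+1}]$. The error is at most $2\theta_i/\mu^2+4n\theta_i+\theta_{i+1}\le2\theta_{i+1}$. This is item 2.

In every piece, $\Delta(T^j)\le2D_i$ and $\theta_i^p=1/2$. Hence $T_{i+1}$ is $(4D_i,\theta_i)$-closed in $A_i$. By Fact~\ref{fact:walk}(4) it is $(4D_i,\theta_i/\mu^3)$-closed in $A[T_i]$. Our parameters satisfy
\[
\theta_i=\eta_{i+1}^3\,\theta_{i+1}^{2\lambda}\le\mu^8\eta_{i+1}^3\qquad\text{and}\qquad\eta_i\le\mu\eta_{i+1}.
\]
So by Lemma~\ref{lem:trans}, $T_{i+1}$ is $(\Gamma^i+4D_i,\eta_{i+1})$-closed in $A$. As $\Gamma^i+4D_i\le\Gamma^{i+1}$, item 3 follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
Correctness follows from Lemma~\ref{lem:correct} by induction. The number of edges is at most $64D_\ell|T_\ell|$, by Corollary~\ref{cor:sparse}. It remains to bound the running time.

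At level $i+1$ there are $O(N_i)$ pieces, each of size $\poly(r,\Gamma^\ell)$ and with entries of at most $\Gamma$ bits. Each vertex of a piece is added at most once per epoch. So a whole epoch of level $i+1$, including its rebuild, takes $N_i\cdot\poly(r,\Gamma^\ell)$ time.

For $i\ge1$, Lemma~\ref{lem:closure} shows that the sum of $|J|^2$ over one epoch of level $i$ is $O(D_{i-1}^2N_i)$. All other changes to $A_i$ correspond to requests that level $i$ has received. So level $i$ sends $O(\Gamma^{2i}N_i)$ requests during the epoch. Consequently the epoch contains $O(r\Gamma^{2i})$ epochs of level $i+1$.

One epoch of level $1$ thus contains at most $r^i\,\Gamma^{O(\ell^2)}$ epochs of level $i+1$. Since $r^iN_i=N_0$, all levels together spend $N_0\,r^{O(1)}\Gamma^{O(\ell^2)}$ time during it. A sequence of $q$ updates has $1+O(q/N_1)$ epochs of level $1$, and $N_0=rN_1\le20\cdot2^\ell n$. The total time is therefore $(n+q)\,r^{O(1)}\Gamma^{O(\ell^2)}$.

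Finally, $r\le2n^{1/\ell}$. Also $\Gamma=(h\log(1/\theta))^{O(\ell)}$, because $\lambda\le\log(1/\theta)$. For $C$ large enough this gives the stated bound.
\end{proof}

\subsection{Extension to Dynamic All-Pairs Effective Resistance}\label{sec:extension}

\begin{proof}[Proof of Theorem~\ref{thm:asc}]
Let $c$ be the least power of two that is at least $2nW$. Let $\mu$ be the largest power of two that is at most $\eps/(3cn^3)$, and let $\theta=\mu^2$. Then $A=(1-\mu)I-\Lap/c$ is a network with the same edges as $G$. Its entries are multiples of $\theta$, and an edge update changes $O(1)$ of them. Apply Theorem~\ref{thm:network}, and let $H$ be the graph on $T$ with weights $c\tilde A(s,s')$.

Let $\SC$ be the Schur complement of $\Lap$ onto $T$. Let $\SC'=c(I-A[T])$, which is the Schur complement of $\Lap+c\mu I$. We compare $\SC$ with $\Lap_H$ in three steps.
\begin{itemize}
\item A vector $x$ on $T$ has a minimum-energy extension whose entries are at most $\|x\|_\infty$ in absolute value. Hence $\SC\preceq\SC'\preceq\SC+c\mu nI$.
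\item $\SC'$ is the sum of the Laplacian $\Lap'$ with weights $cA[T](s,s')$ and a nonnegative diagonal matrix. The trace of this diagonal matrix is $\one^T\SC'\one\le c\mu n$.
\item $\|\Lap'-\Lap_H\|\le4cn\theta\le c\mu n$.
\end{itemize}
So $\|\Lap_H-\SC\|\le3c\mu n\le\eps/n^2$.

Both $\Lap_H$ and $\SC$ annihilate the vectors that are constant on the terminals of each component of $G$. Let $x$ be orthogonal to all these vectors. In each component, the values of $x$ then spread by at least their largest absolute value, and any two vertices are joined by a path of fewer than $n$ edges of weight at least $1$. This gives $x^T\SC x\ge\|x\|^2/n^2$. Therefore $(1-\eps)\SC\preceq\Lap_H\preceq(1+\eps)\SC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Theorem~\ref{thm:asc} with $k=2$ and accuracy $\eps/2$. To answer a query, add $s$ and $t$ to $K$, compute $R_H(s,t)$ exactly in the resulting graph on at most $40$ vertices, and remove $s$ and $t$ from $K$. The answer lies between $R_G(s,t)/(1+\eps/2)$ and $R_G(s,t)/(1-\eps/2)$.
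\end{proof}

\paragraph{Remark.} In a static graph, we can apply Lemma~\ref{lem:closure} to $A$ itself and round $A[T]$ down to multiples of $\theta$. The same comparison then shows that every terminal set $K$ of a $K_h$-minor-free graph has a superset of size at most $5|K|$ that admits a $(1\pm\eps)$-approximate Schur complement with $O(h^4|K|\log^{11}(nW/\eps))$ edges.

\begin{corollary}\label{cor:apps}
In the setting and amortized time of Theorem~\ref{thm:main}, one can deterministically maintain the following.
\begin{enumerate}
\item A $(1\pm\eps)$-approximation, in floating point, of the weighted number of maximal spanning forests. For a connected graph this is the weighted number of spanning trees.
\item Electrical flows for a demand vector $b\in\{-W,\dots,W\}^V$ whose entries are also updated. Whenever $b$ sums to zero on every component, a query $(u,v)$ returns $(\one_u-\one_v)^T\Lap^\dagger b$ with additive error at most $\eps$.
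\end{enumerate}
\end{corollary}
\begin{proof}
(1) Inserting an edge $uv$ of weight $w$ multiplies the count by $1+wR_G(u,v)$, or by $w$ if $R_G(u,v)=\infty$. A deletion is the inverse operation. We compute these factors with accuracy $\eps/(10n^2)$. Initially, and after every $n$ updates, we recompute the count by inserting all edges into an empty graph. There are $n\cdot\poly(h)$ edges, and at most $n^2$ factors accumulate.

(2) Take $c$ as above, a sufficiently small power of two $\mu=1/\poly(nW/\eps)$, and $\theta=\mu^5$. Use the network $(1-2\mu)I-\Lap/c$ on $V$, with one extra vertex $z$ and entries $A(z,y)=\mu^2(b_y+W)$. This network is $K_{h+1}$-minor-free, and for $u\in V$,
\[
P_{\{z\}}(u,z)=c\mu^2\bigl[(\Lap+2c\mu I)^{-1}(b+W\one)\bigr]_u .
\]
With $K=\{u,v,z\}$, Theorem~\ref{thm:network} and Fact~\ref{fact:walk} give this value for $u$ and for $v$, up to an error $2\theta/\mu^2$. We return the difference divided by $c\mu^2$. The term $W\one$ cancels. The nonzero eigenvalues of $\Lap$ are at least $1/n^2$, so $\|(\Lap+2c\mu I)^{-1}b-\Lap^\dagger b\|\le2c\mu n^4\|b\|$. The total error is $\mu\cdot\poly(nW)\le\eps$.
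\end{proof}

\section{A Lower Bound for Graphs with Large Clique Minors}

In this section we prove Theorem~\ref{thm:lower}. As in~\cite{GHP18}, we reduce from vector-matrix-vector multiplication. Here the resistance encodes the size of a cut.

\paragraph{The reduction.} Let $M$ be an $N\times N$ Boolean matrix, and let $h=2N+2$. Let $n$ be the number of vertices of $F_h$, and let $W=nh^6$. Name the branch sets of the minor $R_1,\dots,R_N$, $C_1,\dots,C_N$, $S$ and $S'$, and pick $s\in S$ and $t\in S'$.

The initial graph contains a spanning tree of each branch set, with weight $W$ on its edges. It has one edge of weight $1$ between $S$ and $S'$, and one between $R_i$ and $C_j$ whenever $M_{ij}=1$. When a pair $(u,v)$ arrives, we proceed as follows.
\begin{itemize}
\item Insert an edge of weight $W$ from each $R_i$ to $S$ if $u_i=1$, and to $S'$ otherwise.
\item Insert an edge of weight $W$ from each $C_j$ to $S'$ if $v_j=1$, and to $S$ otherwise.
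\item Query the resistance between $s$ and $t$, and delete the inserted edges.
\end{itemize}

\paragraph{Analysis.} At the time of the query, the edges of weight $W$ form two trees, one containing $s$ and the other containing $t$. The number of unit edges between the two trees is
\[
Y=1+u^TMv+(\one-u)^TM(\one-v)=1+2u^TMv+\one^TM\one-u^TM\one-\one^TMv .
\]
Contracting the trees shows that $R_G(s,t)\ge1/Y$. Sending flow $1/Y$ across each of these edges shows that $R_G(s,t)\le1/Y+n/W$. Since $Y\le h^2/4$, rounding the reciprocal of a $(1\pm h^{-2})$-approximation recovers $Y$. With precomputed row and column sums of $M$, this gives $u^TMv$ using $O(N)$ operations on the graph and $O(N)$ further time.

Suppose that an algorithm as in Theorem~\ref{thm:lower} exists, and assume $\delta\le1$. Split an $N'\times N'$ instance of the problem in Theorem~\ref{thm:oumv} into blocks of size $N=\lceil N'^{\,\alpha}\rceil$. Choose the constant $\alpha>0$ so small that all the $\poly(h)$ terms are $O(N')$. Run the reduction on every block, taking the median of $O(\log N')$ copies if the algorithm is randomized. The total time is $\tilde O((N'/N)^2\cdot N'N^{2-\delta})=\tilde O(N'^{\,3-\alpha\delta})$. This contradicts Theorem~\ref{thm:oumv}. \qed

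\medskip
In the $h\times h\times2$ grid, let the $i$-th branch set consist of row $i$ of the first layer and column $i$ of the second layer. These sets form a $K_h$ minor. Since $n=2h^2$, we obtain the bound $n^{1/2-o(1)}$ already for maximum degree $5$ and accuracy $2/n$.

\appendix

\section{Missing Proofs from Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:cross}]
Draw independent samples $u_i$ and $x_{ij}$ from $\nu$, for distinct $i,j\in\{1,\dots,h\}$. Then independently draw paths $\alpha_{ij}$ from $u_i$ to $x_{ij}$ for $i\ne j$, and $\beta_{ij}$ from $x_{ij}$ to $x_{ji}$ for $i<j$. There are fewer than $2h^4$ pairs of paths. Two paths that have no sample in common are independent copies of $\gamma$. If the lemma fails, then with positive probability all such pairs are disjoint.

In that event, the sets $X_i=\bigcup_j\alpha_{ij}$ are connected and pairwise disjoint. The paths $\beta_{ij}$ are pairwise disjoint, and $\beta_{ij}$ meets $X_i$ and $X_j$ but no other $X_l$. Take a minimal subpath of $\beta_{ij}$ from $X_i$ to $X_j$, and add its inner vertices to $X_i$. This yields a $K_h$ minor, a contradiction.
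\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:walk}]
(1) The row sums of $A^j$ are at most $(1-\mu)^j$. The number $P_T(x,s)$ is the probability that the killed walk from $x$ first enters $T$ at $s$.

(2) The walks from $u$ that end at their first visit to $t$ weigh $g(u,t)/g(t,t)$. This gives the first statement. Let $F(s)=A[T+x](x,s)$. Cutting at the last visit to $x$ gives $P_T(x,s)=g_T(x,x)F(s)$. Cutting an excursion at its first and last visits to $x$ gives the weight $F(s)g_T(x,x)F(s')$.

(3) With $N$ the set of non-terminals, $A[T]=A_{TT}+A_{TN}(I-A_{NN})^{-1}A_{NT}$. This is the formula for the Schur complement, and the row sums are at most $1-\mu$ by (1). Every walk between terminals splits uniquely into excursions.

(4) Let $g'$ be the Green's function of $A'$. Every walk loses weight, so any family of walks from $u$ to $v$ loses at most $(g-g')(u,v)=(g(A-A')g')(u,v)\le\eta/\mu^2$.
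\end{proof}

\section{Missing Proof from Section~\ref{sec:props}}\label{app:division}

\begin{proof}[Proof of Lemma~\ref{lem:division}]
Let $H^+\supseteq H$ be the graph of the pairs $s\ne s'$ with $A[T](s,s')\ge\theta^5$. By Corollary~\ref{cor:sparse}, every set $U$ spans at most $64D|U|$ edges of $H^+$. Hence $H^+$ has an orientation with out-degrees at most $128D$. Set
\[
\beta=\frac1{96r\lambda},\qquad z=\lfloor\lambda/\beta\rfloor+1,\qquad k=\lceil C'h^4Dz\rceil,\qquad R=k^2z/\beta,
\]
where $C'$ is a large absolute constant.

\emph{Finding a separator.} Let $U\subseteq T$ have size $N>R$. We find a set $Z$ with $|Z|\le2\beta N$ such that every component of $H[U]-Z$ has at most $0.9N$ vertices. Start with $Z_0=\emptyset$, and run at most $k$ rounds.

In a round, we partition $H[U]-Z_0$ by ball growing. From any remaining vertex, grow a breadth-first ball in the remaining graph, until the next layer has at most $\beta$ times as many vertices as the ball. Remove the ball and this layer, and repeat. Each ball has at most $z$ layers.

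If all balls have at most $0.9N$ vertices, return $Z_0$ together with the removed layers. Otherwise, record the breadth-first tree of the large ball, and add to $Z_0$ every vertex whose subtree has more than $N/k$ vertices. This adds at most $kz$ vertices. So $|Z_0|\le k^2z\le\beta N$ throughout, and a returned set has size at most $2\beta N$.

\emph{Some round returns.} Suppose instead that $k$ trees are recorded. Each contains more than $0.9N$ vertices. So the set $U'$ of vertices that lie in at least $2k/3$ of the trees has size at least $N/2$. Any two vertices of $U'$ lie in at least $k/3$ common trees. Draw $u,v$ uniformly from $U'$, choose a common tree uniformly, and take the path from $u$ to $v$ in that tree. Let $\pi(s)$ be the probability that this path contains $s$. Then $\sum_s\pi(s)\le2z$.

A tree path through $s$ has an endpoint in the subtree of $s$. This subtree has more than $N/k$ vertices in at most one of the trees. So its sizes sum to at most $2N$ over all the trees, and
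\[
\pi(s)\le\frac3k\cdot\frac{2\cdot2N}{N/2}=\frac{24}k .
\]

We now lift these paths to $A$. For an edge $ss'$ of $H$, the excursions from $s$ to $s'$ that visit some $x\notin T$ with $P_T(x,s)<\theta/n$ weigh less than $\theta$ in total. So we can fix an excursion of positive weight all of whose inner vertices $x$ satisfy $P_T(x,s)\ge\theta/n\ge\theta^2$. Replace each edge of the tree path by its excursion.

Suppose two lifted paths meet. If they meet at a terminal, then the tree paths share a vertex. If they meet at $x\notin T$, then the tree paths contain vertices $s$ and $s'$, respectively, with $P_T(x,s),P_T(x,s')\ge\theta^2$. By~\eqref{eq:triangle}, either $s=s'$ or $ss'$ is an edge of $H^+$. Using the orientation of $H^+$, two independent lifted paths therefore meet with probability at most
\[
\sum_s\pi(s)^2+2\sum_{ss'\in H^+}\pi(s)\pi(s')\le(1+256D)\cdot\frac{24}k\cdot2z<\frac1{2h^4}.
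\]
This contradicts Lemma~\ref{lem:cross}.

\emph{Recursion.} Group the components of $H[U]-Z$ into two sets $U_1,U_2$, each of size at most $0.9N$. Recurse on $U_1\cup Z$ and $U_2\cup Z$, which have size at most $0.94N$. We start from $U=T$ and stop at sets of size at most $R$; these are the pieces.

The recursion has depth at most $12\lambda$. Each step multiplies the total size of the sets by at most $1+2\beta$, so the final total is at most $(1+1/(2r))|T|$. A boundary vertex that lies in $j\ge2$ pieces adds $j-1\ge j/2$ to the excess over $|T|$. Hence the boundary size is at most $|T|/r$. A round on $U$ takes $\tilde O(D|U|)$ time, which gives the stated running time.
\end{proof}

\end{document}
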